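\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\pv}{p.v.}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title[The tetrahedral and trilinear Hilbert transforms]{Iterated logarithm bounds for the tetrahedral and trilinear Hilbert transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
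\begin{abstract}
We prove that the tetrahedral Hilbert transform, truncated to $r<|\tau|<R$, maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ to $L^p$ with norm at most a power of $\log\log(R/r)$, for H\"older exponents with $2<p_i<\infty$ and $1<p<2$. The best earlier bound was $(\log(R/r))^{3/4}$. Our bound passes to the trilinear Hilbert transforms, uniformly over all real slopes.

For distinct nonzero slopes we also prove a sparse bound with the same loss. Multilinear extrapolation then gives weighted and vector-valued estimates that reach down to $p>\frac23$.

The proof uses neither wave packets nor inverse theorems. It applies Bernstein's inequality to an ordered product of single scale operators.
\end{abstract}

\maketitle

\section{Introduction}
Multilinear extrapolation turns one estimate into many. By the theorems of Li, Martell, and Ombrosi \cite{LMO20} and of Nieraeth \cite{Ni19}, a single sparse bound yields weighted and vector-valued bounds in a whole range of exponents. The main example in both works is the bilinear Hilbert transform of Lacey and Thiele \cite{LT99}, whose sparse bound is due to Culiuc, Di Plinio, and Ou \cite{CDO18}. Extrapolation cannot supply the first estimate, however. The next operator in line is the trilinear Hilbert transform
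\[
H_a(f_1,f_2,f_3)(x):=\pv\int_\R f_1(x+a_1\tau)f_2(x+a_2\tau)f_3(x+a_3\tau)\,\frac{\mathrm{d}\tau}{\tau},\qquad a\in\R^3,
\]
and for it this first estimate is a long-standing problem. The obstacle is a symmetry under quadratic modulations, which linear wave packets do not detect.

Every $H_a$ is contained in the tetrahedral Hilbert transform, that is, the simplex Hilbert transform of degree three,
\[
S(F_1,F_2,F_3)(X):=\pv\int_\R F_1(X+\tau e_1)F_2(X+\tau e_2)F_3(X+\tau e_3)\,\frac{\mathrm{d}\tau}{\tau},\qquad X\in\R^3,
\]
see \cite{KTZ15,ZK17}. It is conjectured that $S$ satisfies $L^p$ bounds. Progress is measured by the norms of the truncations $H_a^{r,R}$ and $S^{r,R}$ to $r<|\tau|<R$, for which H\"older's inequality gives $O(\log(R/r))$. Tao \cite{Ta16} obtained $o(\log(R/r))$ for multilinear Hilbert transforms, and Zorin-Kranich \cite{ZK17} did so for simplex transforms. Durcik, Kova\v{c}, and Thiele \cite{DKT19} then gained a power. For $S$ their bound is $(\log(R/r))^{3/4}$, at suitable exponents.

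Two recent preprints of OpenAI settle special cases. The first bounds the simplex transform of degree two, the triangular Hilbert transform, at the symmetric point \cite{OA26a}. The second bounds $H_{(1,2,3)}$ from $L^3\times L^3\times L^3$ to $L^1$ \cite{OA26b}. Further exponents, sparse bounds, and weighted estimates were then obtained by Hu \cite{Hu26}. As far as we know, \cite{DKT19} has remained the best result for $S$, and also for $H_a$ with general real slopes.

In this paper we prove that, for an absolute constant $\kappa$,
\begin{equation}\label{eq:intro}
\|S^{r,R}(F_1,F_2,F_3)\|_{L^p}\lesssim\big(\log\log(R/r)\big)^\kappa\prod_{i=1}^3\|F_i\|_{L^{p_i}}
\end{equation}
whenever $2<p_i<\infty$, $1<p<2$, $\frac1p=\sum_i\frac1{p_i}$, and $R\geq16r$. In fact any $N$ dyadic scales contribute at most $(\log 2N)^\kappa$ in absolute value. Hence the contributions of all dyadic scales form a sequence in $\ell^\sigma$ for every $\sigma>1$, while the case $\sigma=1$ would give the conjecture at these exponents. We also prove a sparse bound for $H_a^{r,R}$ with the same loss, for any distinct nonzero real slopes, and we apply the results of \cite{Ni19} to it.

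We do not remove the iterated logarithm, so the conjecture itself remains open. In particular our results do not contain those of \cite{OA26b,Hu26}, which have no such loss, and we do not use them.

\subsection{Ordered products}
In symmetric coordinates, one scale of $S$ is an operator
\[
T_jw(s,x,y)=\int\psi_j(s+t+x+y)\,g(s,t,x)\,h(s,t,y)\,w(t,x,y)\dd t,
\]
and we may take it to be a self-adjoint contraction on $L^2$. The sum $\sum_{j=1}^NT_j$ is the derivative at $\zeta=0$ of
\[
U(\zeta)=(1+\zeta T_N+\zeta^2T_N^2)\cdots(1+\zeta T_1+\zeta^2T_1^2),
\]
and $U(\zeta)$ is a contraction for small imaginary $\zeta$. If $U$ has polynomial size in $N$ on a disc of radius $\rho$, then Bernstein's inequality bounds the derivative by $\rho^{-1}\log N$. We can therefore afford a polynomial loss, provided that it occurs only once.

The Taylor coefficients of $U$ are words in the $T_j$ whose scales are \emph{ordered}. To estimate them we view $w(t,\cdot,\cdot)$ as the kernel of an operator from $L^2(\mathrm{d}y)$ to $L^2(\mathrm{d}x)$. Then $g$ and $h$ act as multipliers on the left and on the right, which operator norms do not see. Passing from $L^\infty$ to operator norms and back costs a polynomial factor. In between, each letter of a word costs a power of $\log N$, by a John--Nirenberg inequality for operators. We prove that inequality with the same ordered product.

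The logarithmic loss for Carleson sequences of matrices was studied by Nazarov, Pisier, Treil, and Volberg \cite{NPTV02}. Complex methods for products of operators that are isometric on a line occur in the theory of Volterra operators \cite{GK70} and in trace inequalities \cite{SBT17}. We also use the Rademacher--Menshov decomposition, Young's estimate for Stieltjes sums \cite{Yo36}, Stein's random translations \cite{St61}, and a stopping time as in \cite{CDO18}.

The plan of the paper is the following.
\begin{itemize}
\item Section~\ref{sec:prelim} contains the main results and the John--Nirenberg inequality.
\item Section~\ref{sec:proof} contains the estimate for ordered words and the proofs of the main results.
\item Section~\ref{sec:app} derives \eqref{eq:intro} and the weighted and vector-valued estimates.
\end{itemize}

\section{Operators along a moving diagonal}\label{sec:prelim}
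\subsection{Setting and main results}
We write $\langle f\rangle_{q,I}:=\big(\frac1{|I|}\int_I|f|^q\big)^{1/q}$ and
\[
M_q(f_0,f_1,f_2,f_3)(x):=\sup_{I\ni x}\prod_{i=0}^3\langle f_i\rangle_{q,I},
\]
where $I$ runs over intervals. Implicit constants in $\lesssim$ are absolute or depend on the exponents. In the sparse and weighted estimates they may also depend on the slopes.

\begin{definition}
A \emph{bump} is a real function $\beta$ supported in $[-1,1]$ with Lipschitz constant at most $1$. We put $\beta_r:=r^{-1}\beta(\cdot/r)$. A \emph{lacunary kernel of length $N$} is a sum $\Psi=\sum_{j=1}^N\psi_j$ with $\psi_j:=\psi^j_{r_j}$, where the $\psi^j$ are bumps of integral zero and $r_1>\dots>r_N>0$ are scales whose ratios are powers of two.
\end{definition}
Every bump satisfies $|\beta|\leq\varphi$, where $\varphi(u):=(1-|u|)_+$ is a bump of integral one. With $e_0:=0$ and $a_0:=0$ we set
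\[
\mathcal S_\Psi(F):=\int_{\R^3}\int_\R\Psi(\tau)\prod_{i=0}^3F_i(X+\tau e_i)\dd\tau\dd X,\qquad
\mathcal H_{\Psi,a}(f):=\int_\R\int_\R\Psi(\tau)\prod_{i=0}^3f_i(x+a_i\tau)\dd\tau\dd x.
\]
In the two main results, $\kappa$ is an absolute constant and $\Psi$ is any lacunary kernel of length $N$.

\begin{theorem}[The tetrahedral form]\label{thm:tetra}
Let $p_0,\ldots,p_3\in(2,\infty)$ with $\sum_i\frac1{p_i}=1$. Then
\[
|\mathcal S_\Psi(F)|\lesssim(\log 2N)^\kappa\prod_{i=0}^3\|F_i\|_{L^{p_i}(\R^3)}.
\]
\end{theorem}

\begin{theorem}[Sparse bound for the trilinear forms]\label{thm:sparse}
Let $a_1,a_2,a_3\in[-1,1]$ be distinct and nonzero, and let $2<q<\infty$. For bounded compactly supported $f_i$ we have
\[
|\mathcal H_{\Psi,a}(f)|\lesssim(\log 2N)^\kappa\|M_q(f_0,f_1,f_2,f_3)\|_{L^1(\R)}.
\]
\end{theorem}

Throughout the proofs $n\geq10$ is an integer and $N<2^n$. We write $X\lessapprox Y$ if $X\leq Cn^CY$ with an absolute constant $C$. Functions are Borel and defined everywhere.

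\subsection{Polynomials and variation}
\begin{lemma}\label{lem:bern}
Let $F$ be a polynomial with values in a Hilbert space. Suppose that $\|F\|\leq a$ on the segment $[-i\rho,i\rho]$ and that the mean of $\|F\|$ over the circle $|\zeta|=\rho$ is at most $B$. Then for every integer $m\geq1$,
\[
\|F'(0)\|\leq\frac{2m}{\rho}(a+2^{-m}B).
\]
\end{lemma}
\begin{proof}
By Cauchy's estimates, the Taylor polynomial of degree $m$ differs from $F$ by at most $2^{-m}B$ for $|\zeta|\leq\rho/2$. Pair it with a unit vector and apply Bernstein's inequality $|P'(0)|\leq m\max_{[-1,1]}|P|$, rescaled to the segment $[-i\rho/2,i\rho/2]$.
\end{proof}
The bound on the segment will come from the identity $|1+i\lambda-\lambda^2|^2=1-\lambda^2+\lambda^4$. By the spectral theorem it gives
\begin{equation}\label{eq:contr}
\|1+\zeta Z+\zeta^2Z^2\|\leq1\qquad\text{if }Z=Z^*,\ \|Z\|\leq1,\ \zeta\in[-i,i].
\end{equation}

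For a sequence $G=(G_j)$ of length at most $2^n$ in a Hilbert space, put
\[
\|G\|_V:=\max_j\|G_j\|+\sup_{j_0<j_1<\cdots}\Big(\sum_i\|G_{j_i}-G_{j_{i-1}}\|^2\Big)^{1/2}.
\]
For a sequence $X=(X_j)$ of operators, let $[X]$ be the supremum of $\|(X_jf)_j\|_V$ and $\|(X_j^*f)_j\|_V$ over unit vectors $f$. A decreasing sequence of orthogonal projections has $[X]\leq2$. For an integer interval $B=(a,b]$ we write $\Delta_BG:=G_b-G_a$.

Every integer interval is a disjoint union of dyadic ones, at most two of each length. Therefore
\begin{equation}\label{eq:rm}
\|G\|_V\lessapprox\min_j\|G_j\|+\Big(\sum_{B\text{ dyadic}}\|\Delta_BG\|^2\Big)^{1/2}.
\end{equation}
Moreover, the binary expansion of $j$ gives
\begin{equation}\label{eq:binary}
G_j-G_0=\sum_{\nu=0}^{n}\ \sum_{B\in\mathcal B_\nu:\,j\in B^+}\Delta_BG.
\end{equation}
Here $\mathcal B_\nu$ consists of the intervals $B=(2k2^\nu,(2k+1)2^\nu]$, and $B^+:=[(2k+1)2^\nu,(2k+2)2^\nu)$. For fixed $\nu$ the intervals $B$ are disjoint, and so are the $B^+$.

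\begin{lemma}\label{lem:rm}
\begin{enumerate}[(i)]
\item Let $\mathcal K_1\subseteq\mathcal K_2\subseteq\cdots$ be subspaces, and let $S_j$ be linear maps with $\sum_{j\geq k}\|S_jf\|^2\leq\|f\|^2$ for $f\in\mathcal K_k$. If $G_j\in\mathcal K_j$ for all $j$, then
\[
\Big(\sum_j\|S_jG_j\|^2\Big)^{1/2}\leq(n+1)\|G\|_V.
\]
The same holds with the order of the indices reversed.
\item Let $X,X'$ be sequences of operators. If $X''_l:=X_lX'_l$ or $X''_l:=\sum_{1\leq j\leq l}(X_j-X_{j-1})X'_j$, then $[X'']\lessapprox[X][X']$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), set $G_0:=0$ and use \eqref{eq:binary}. For each $\nu$ we have
\[
\sum_{B\in\mathcal B_\nu}\sum_{j\in B^+}\|S_j\Delta_BG\|^2\leq\sum_{B\in\mathcal B_\nu}\|\Delta_BG\|^2\leq\|G\|_V^2,
\]
and Minkowski's inequality gives the claim.

For (ii), assume $[X]=[X']=1$ and let $B_i=(a_i,b_i]$ be disjoint increasing intervals. Call a family $(D_i)$ square summable if $\sum_i(\|D_if\|^2+\|D_i^*f\|^2)\lessapprox\|f\|^2$. By (i), the families $(\Delta_{B_i}X)X'_{a_i}$ and $X_{b_i}\Delta_{B_i}X'$ are square summable. They add up to the increments of the product, which settles the first case.

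In the second case the increment over $B_i$ is
\[
(\Delta_{B_i}X)X'_{a_i}+\sum_{j\in B_i}(X_j-X_{j-1})(X'_j-X'_{a_i}).
\]
Expand the last factor by \eqref{eq:binary}, with the origin moved to $a_i$. For each $\nu$ this gives operators $D_i=\sum_B(\Delta_{B^+\cap B_i}X)(\Delta_BX')$, with $B\subseteq B_i$. By the Cauchy--Schwarz inequality,
\[
\|D_if\|^2\leq\sum_B\|\Delta_BX'f\|^2,\qquad\|D_i^*f\|^2\leq\sum_B\|\Delta_{B^+\cap B_i}X^*f\|^2.
\]
Summing over $i$ shows that $(D_i)$ is square summable.
\end{proof}

\subsection{A John--Nirenberg inequality}\label{sec:jn}
We work on $\T=\R/\Z$, write $|u|$ for the distance to $\Z$, and periodize all kernels. Fix
\begin{equation}\label{eq:scales}
L:=2^{100n^2},\qquad\eps:=L^{-10},\qquad 0<r_0\leq10^{-2},\qquad 0<r_j\leq\eps^2r_{j-1}\quad(1\leq j\leq N).
\end{equation}
For a bounded function $w$ on $\T^2$, a kernel $\phi$, and $c\in\T$, define an operator on $L^2(\T)$ by
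\[
w[\phi]^cb(x):=\int_\T\phi(x+y+c)\,w(x,y)\,b(y)\dd y.
\]
Schur's test gives $\|w[\phi]^c\|\leq\|w\|_\infty\|\phi\|_1$. To keep track of supports we use
\[
d_c(x,y):=\min(|x-y|,|x+y+c|).
\]
This is the pseudometric of the quotient of $\T$ by a reflection. Its balls of radius $r$ have measure at most $4r$.

\begin{definition}
A \emph{test system} consists of disjoint integer intervals $[l_1,k_1],[l_2,k_2],\ldots\subseteq[1,N]$, in increasing order, and of bumps $\alpha^i,\beta^i$ with $\int\alpha^i=\int\beta^i$. It is \emph{simple} if $l_i=k_i=i$ and $\beta^i=0$ for all $i$. To a test system and functions $w_1,\ldots,w_N$ we associate the operators
\begin{equation}\label{eq:Y}
Y_i^c:=w_{k_i}[\alpha^i_{r_{k_i}}]^c-w_{l_i}[\beta^i_{r_{l_i}}]^c.
\end{equation}
They are called \emph{$A$-Carleson} if $\|Y_i^c\|\leq A$ for all $i$ and $c$, and if for all arcs $I$ and all $b\in L^2(\T)$,
\[
\sum_{i:\,r_{l_i}\leq|I|}\int_I\big(\|Y_i^cb\|^2+\|(Y_i^c)^*b\|^2\big)\dd c\leq A^2|I|\,\|b\|^2.
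\]
A set $E\subseteq\T^2$ is \emph{$\delta$-thin} if $|\{c\in I:(c,y)\in E\}|\leq\delta r_0$ for every $y$ and every arc $I$ of length $r_0$.
\end{definition}

In the Carleson condition the vector $b$ is chosen before $c$. The next proposition lets us choose it after $c$.

\begin{proposition}\label{prop:jn}
Let $|w_j|\leq L$ and $A\geq1$, and suppose that the operators \eqref{eq:Y} are $A$-Carleson. There is an $\eps^2$-thin set $E$ such that, for every $c$ and every $b$ vanishing on $\{y:(c,y)\in E\}$,
\[
\sum_i\|Y_i^cb\|^2\lessapprox A^2\|b\|^2.
\]
If the test system is simple, then also $\big\|(\sum_{i\leq l}Y_i^cb)_l\big\|_V\lessapprox A\|b\|$. The set $E$ depends in a Borel manner on any parameter on which the $w_j$ do.
\end{proposition}

\begin{lemma}\label{lem:energy}
Let $\E_i$ be the conditional expectations of a filtration of finite $\sigma$-algebras on a probability space $\Omega$. Let $Z_i$, $1\leq i\leq N$, be adapted self-adjoint operators on a Hilbert space with
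\[
\|Z_i\|\leq1,\qquad\|\E_{i-1}Z_i\|\leq\frac1N,\qquad\E_k\sum_{i>k}Z_i^2\leq1.
\]
Let $v_k$ be a vector measurable at time $k$, and put $v_i:=(1+\zeta Z_i+\zeta^2Z_i^2)v_{i-1}$ for $i>k$. There is an absolute constant $c_0\in(0,1)$ such that $\|v_N\|_{L^2(\Omega)}\leq2\|v_k\|_{L^2(\Omega)}$ whenever $|\zeta|\leq c_0/n$.
\end{lemma}
\begin{proof}
All norms are taken in $L^2(\Omega)$. Put $\sigma_i:=\|Z_iv_{i-1}\|$. Lemma~\ref{lem:rm}(i) gives $(\sum_i\sigma_i^2)^{1/2}\lesssim n\|v\|_V$. We have
\[
v_i-v_{i-1}=m_i+\zeta(\E_{i-1}Z_i)v_{i-1}+\zeta^2(\E_{i-1}Z_i^2)v_{i-1},
\]
where the $m_i$ are martingale differences with $\|m_i\|\leq2|\zeta|\sigma_i$. The norms of the middle terms sum to at most $|\zeta|\|v\|_V$. For an interval $B$ and a unit vector $f$, Lemma~\ref{lem:rm}(i) applied to the martingale $\E_{i-1}f$ gives
\[
\Big|\sum_{i\in B}\langle(\E_{i-1}Z_i^2)v_{i-1},f\rangle\Big|=\Big|\sum_{i\in B}\langle Z_iv_{i-1},Z_i\E_{i-1}f\rangle\Big|\lesssim n\Big(\sum_{i\in B}\sigma_i^2\Big)^{1/2}.
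\]
Hence $\|v\|_V\leq\|v_k\|+C(n|\zeta|+n^2|\zeta|^2)\|v\|_V$. The last term can be absorbed if $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jn}]
\emph{Step 1. Passing to a filtration.} Let $\mathcal F_j$ be generated by the dyadic arcs whose length lies in $(\eps r_j/2,\eps r_j]$. Let $\bar Y_i$ be the conditional expectation of $c\mapsto Y_i^c$ on $\mathcal F_{k_i}$. Bumps are Lipschitz, so $\|\bar Y_i-Y_i\|\leq4L\eps$. It is therefore enough to prove the conclusions for the $\bar Y_i$.

For a simple system, let $\mathcal B$ be the family of dyadic subintervals of $(0,2^n]$ and put $\sigma_i:=1$. Otherwise let $\mathcal B$ be the family of singletons and let the $\sigma_i$ be independent random signs. On $L^2(\T;\C\oplus\ell^2(\mathcal B))$ define the self-adjoint operators
\[
Z_i\big(b,(b_B)_B\big):=\frac{\sigma_i}{A\sqrt{n+1}}\Big(\bar Y_i^*\sum_{B\ni i}b_B,\ \big(\one_{B}(i)\bar Y_ib\big)_B\Big).
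\]
Restrict $c$ to an atom of $\mathcal F_0$. We filter by $\mathcal F_{k_i}$ together with $\sigma_1,\ldots,\sigma_i$, and check the hypotheses of Lemma~\ref{lem:energy}.

Each $i$ lies in at most $n+1$ members of $\mathcal B$. Thus $\|Z_i\|\leq1$ and
\[
\big\|Z_i\big(b,(b_B)_B\big)\big\|^2\leq A^{-2}\Big(\|\bar Y_ib\|^2+\sum_B\|\bar Y_i^*b_B\|^2\Big).
\]
An atom of $\mathcal F_{k_i}$ is longer than $r_{l_{i'}}$ for all $i'>i$. So the Carleson condition and Jensen's inequality give the third hypothesis. With random signs we have $\E_{i-1}Z_i=0$. For a simple system, let $I$ be an atom of $\mathcal F_{i-1}$. The integral $\int_I\alpha^i_{r_i}(u+c)\dd c$ is bounded by $1$, and it vanishes unless $-u$ is within $r_i$ of an endpoint of $I$. Hence $\|\E_{i-1}Z_i\|\leq4Lr_i/|I|\leq8L\eps\leq\frac1N$.

\emph{Step 2. The ordered product.} Put $U_i:=1+\zeta Z_i+\zeta^2Z_i^2$ and $U_{>i}:=\cdots U_{i+2}U_{i+1}$, and let $|\zeta|=c_0/n$. Then
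\[
U_{>0}=1+\sum_iU_{>i}(U_i-1).
\]
The operator $U_i-1$ is a sum of at most six operators $P$, each measurable at time $i$. Each of them has, for some $r\in\{r_{l_i},r_{k_i}\}$, a kernel of size $O(L^2/r)$ supported where $d_c\leq4r$. The factor $U_{>i}$ enlarges supports by at most $r$.

Let $\mathbf e:=(1,0)\in\C\oplus\ell^2(\mathcal B)$ and $R(\cdot,y):=U_{>i}\big(P(\cdot,y)\mathbf e\big)$. Then $R$ is supported where $d_c\leq5r$, so by the Cauchy--Schwarz inequality
\[
\|U_{>i}P(b\mathbf e)\|^2\leq20r\int_\T\|R(\cdot,y)\|_{2}^2\,|b(y)|^2\dd y.
\]
By Lemma~\ref{lem:energy}, the expectation of $r\|R(\cdot,y)\|_2^2$ is $O(L^4)$ for every $y$. Sum over $i$ and $P$, and average over the signs and over the circle $|\zeta|=c_0/n$. This produces a function $W(c,y)\geq0$, given by an explicit formula in the $w_j$, such that
\[
\operatorname{mean}_{\zeta,\sigma}\|U_{>0}(b\mathbf e)\|^2\leq\int_\T W(c,y)|b(y)|^2\dd y.
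\]
For every $y$, the mean of $W(\cdot,y)$ on each atom of $\mathcal F_0$ is $O(N^2L^4)$. By Chebyshev's inequality, $E:=\{W>\eps^{-3}\}$ is $\eps^2$-thin.

\emph{Step 3. Bernstein's inequality.} Fix $c$, and let $b$ be a unit vector vanishing on $\{y:(c,y)\in E\}$. Consider $F(\zeta):=U_{>0}(b\mathbf e)$, with values in the $L^2$ space over the signs. By \eqref{eq:contr} and Step~2, Lemma~\ref{lem:bern} applies with $a=1$, $B=\eps^{-3/2}$, and $\rho=c_0/n$. With $m=1500n^2$ it gives $\|F'(0)\|\lessapprox1$. Since $F'(0)=\sum_iZ_i(b\mathbf e)$, this means that
\[
\sum_{B\in\mathcal B}\Big\|\sum_{i\in B}\bar Y_ib\Big\|^2\lessapprox A^2.
\]
The singletons give the first conclusion, and \eqref{eq:rm} gives the second.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
Both main results follow from one estimate on the torus. Its multipliers may be unbounded on small sets and may be switched off as the scale decreases. This generality is needed only for the sparse bound.

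Given scales $r_j$, call a sequence $(g_j)$ of functions on $\T^3$ \emph{admissible} if it has the following two properties.
\begin{itemize}
\item We have $g_j=g\chi_j$, where $|g|\leq2^n$ and the $\chi_j$ are indicators of a decreasing sequence of sets.
\item For every arc $I$ of length $2r_j$ and all values of the other variables,
\[
\int_I|g_j(s,t,x)|^2\dd s\leq r_j,\qquad\int_I|g_j(s,t,x)|^2\dd t\leq r_j.
\]
\end{itemize}
For example, $g_j=g/2$ is admissible if $|g|\leq1$. For admissible $g_j=g\chi_j$ and $h_j=h\chi_j'$, and bumps $\psi^j$ of integral zero, put $\psi_j:=\psi^j_{r_j}$ and
\[
T_jw(s,x,y):=\int_\T\psi_j(s+t+x+y)\,g_j(s,t,x)\,h_j(s,t,y)\,w(t,x,y)\dd t.
\]
By the Cauchy--Schwarz inequality, the modulus of this kernel has integral at most $1$ in $s$ and in $t$. So $T_j$ is a contraction on every $L^p(\T^3)$, $1\leq p\leq\infty$.

\begin{theorem}\label{thm:periodic}
Let $r_1\leq10^{-2}$ and $r_{j+1}\leq r_j/2$. For all bounded functions $K,J$ on $\T^3$,
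\[
\Big|\sum_{j=1}^N\langle T_jK,J\rangle\Big|\lessapprox\|K\|_2\|J\|_2+2^{-n}\|K\|_\infty\|J\|_\infty.
\]
\end{theorem}

In the next three lemmas the indices run from $0$ to $N$ and the scales satisfy \eqref{eq:scales}. The first is a Littlewood--Paley inequality. In it we fix $s$ and regard $g$ as a function of $c'=s+t$ and $x$. Convolutions act in $c'$.

\begin{lemma}\label{lem:lp}
Let $\phi_j$ be kernels with $\sum_{j\leq k}|\widehat{\phi_j}(\xi)|^2\lesssim(1+r_k^2\xi^2)^{-1}$ for all $k$ and $\xi$. If $Q_j\in L^2(\T^2)$ and $Q_j=\chi_jQ_j$, then
\[
\sum_j\|\phi_j*(gQ_j)\|_2^2\lessapprox\|Q\|_V^2.
\]
\end{lemma}
\begin{proof}
Let $\Theta(u):=e^{-u}\one_{(0,\infty)}(u)$. Admissibility gives $\Theta_{r_k}*|g_k|^2\lesssim1$. For $f=\chi_kf$, Plancherel's theorem and the Cauchy--Schwarz inequality yield
\[
\sum_{j\leq k}\|\phi_j*(gf)\|_2^2\lesssim\|\Theta_{r_k}*(g_kf)\|_2^2\leq\int(\Theta_{r_k}*|g_k|^2)(\Theta_{r_k}*|f|^2)\lesssim\|f\|_2^2.
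\]
Now apply Lemma~\ref{lem:rm}(i) with the order reversed.
\end{proof}

Write $w^s:=w(s,\cdot,\cdot)$. A sequence $(w_j)_{j=0}^N$ of functions on $\T^3$ is \emph{$A$-regular} if, for every $s$, the following hold:
\begin{itemize}
\item $\|w_j^s[\beta_{r_j}]^c\|\leq A$ for all $j$, all $c$, and all bumps $\beta$;
\item for every test system, the operators \eqref{eq:Y} associated with $(w_j^s)$ are $A$-Carleson.
\end{itemize}
A \emph{modification} $(T_j')$ of $(T_j)$ is obtained by replacing $g(s,t,x)$ by zero where $(s+t,x)\in E_t'$, and $h(s,t,y)$ by zero where $(s+t,y)\in E_t$. Here $E_t$ and $E'_t$ are $\eps$-thin sets that are jointly Borel in all variables.

\begin{lemma}\label{lem:step}
There is a number $\Gamma$ with $1\leq\Gamma\lessapprox1$ such that the following hold whenever $|w_j|\leq L$ and $A\geq1$.
\begin{enumerate}[(i)]
\item Suppose that $(w_j^t[\psi_j])_{j\geq1}$ is $A$-Carleson for every $t$. Then for some modification, the sequence $u_l:=\sum_{j>l}T_j'w_j$ is $\Gamma A$-regular.
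\item Suppose that $(w_j)$ is $A$-regular. Then for some modification, $((T_j'w_j)^s[\psi_j])_{j\geq1}$ is $\Gamma A$-Carleson for every $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts we apply Proposition~\ref{prop:jn}, for each $t$, to certain test systems and to the adjoint operators. The unions of the resulting sets are $E_t$ and $E_t'$, respectively. For an operator $X$ attached to $(t,c')$, let $X^\circ$ be $X$ multiplied on the right by the indicator of $\{y:(c',y)\notin E_t\}$ and on the left by that of $\{x:(c',x)\notin E'_t\}$. The bounds of Proposition~\ref{prop:jn} then hold for these compressed operators and for their adjoints, on all vectors.

Fix $s$ and use $c'=s+t$ as a variable in place of $t$. We regard $g,\chi_j,h,\chi_j'$ as multiplication operators that depend on $c'$. We only estimate the operators in the conclusions, since their adjoints are treated by exchanging $(x,g)$ with $(y,h)$. Fix a unit vector $b\in L^2(\T)$ and an arc $I$, and let $k\geq1$ be the least index with $r_k\leq|I|$. Admissibility gives
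\begin{equation}\label{eq:hb}
\int_{5I}\|h_kb\|^2\dd c'\lesssim|I|.
\end{equation}
For a bump $\beta$ and a function $f$ with values in $L^2(\T)$, admissibility and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cs}
\|\beta_{r_l}*(g_lf)(c)\|^2\leq\int|\beta_{r_l}(c-c')|\,\|f(c')\|^2\dd c'.
\end{equation}

\emph{Proof of (i).} We use the simple test system given by the $\psi^j$. Put
\[
Q_l(c'):=\sum_{j>l}\chi_j\big(w_j^t[\psi_j]^{c'}\big)^\circ\chi_j'\,hb.
\]
Proposition~\ref{prop:jn} and two applications of Lemma~\ref{lem:rm}(ii) show that, for all $i$ and $c'$,
\begin{equation}\label{eq:Q}
\|(Q_l(c'))_{l\geq i}\|_V\lessapprox A\|h_ib\|.
\end{equation}
Let $\beta$ be a bump and $j>l$. On the support of $\psi_j(x+y+c')$ we have
\[
|\beta_{r_l}(x+y+c)-\beta_{r_l}(c-c')|\leq\eps^2r_l^{-1}\one_{\{|c-c'|\leq2r_l\}}.
\]
Hence, up to an error of norm at most $4^{n+1}NL\eps^2\leq2^{-n}$,
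\begin{equation}\label{eq:avg}
u_l^s[\beta_{r_l}]^cb=\beta_{r_l}*(g_lQ_l)(c).
\end{equation}
Together with \eqref{eq:cs}, \eqref{eq:Q}, and the admissibility of $h_l$, this gives $\|u_l^s[\beta_{r_l}]^c\|\lessapprox A$.

Now take a test system, with operators $Y_i$ associated with $(u_l^s)$, and keep only those $i$ with $l_i\geq k$. Put $\phi_{k_i}:=\alpha^i_{r_{k_i}}-\beta^i_{r_{l_i}}$, and $\phi_j:=0$ for other $j$. Since
\[
|\widehat{\phi_{k_i}}(\xi)|\lesssim\min\big(r_{l_i}|\xi|,\,1,\,(r_{k_i}|\xi|)^{-1}\big)
\]
and the intervals $[l_i,k_i]$ are disjoint, these kernels satisfy the hypothesis of Lemma~\ref{lem:lp}. By \eqref{eq:avg}, up to an error $2^{1-n}$,
\[
Y_i^cb=\phi_{k_i}*(gQ_{k_i})(c)+\beta^i_{r_{l_i}}*\big(g_{l_i}(Q_{k_i}-Q_{l_i})\big)(c).
\]
For $c\in I$ we may replace $Q_l$ by $\one_{5I}Q_l$. By \eqref{eq:hb} and \eqref{eq:Q}, the sequence $(\one_{5I}Q_l)_{l\geq k}$ in $L^2(\T^2)$ has $V$-norm $\lessapprox A|I|^{1/2}$. Applying Lemma~\ref{lem:lp} to the first term and \eqref{eq:cs} to the second, we get $\sum_i\int_I\|Y_i^cb\|^2\dd c\lessapprox A^2|I|$.

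\emph{Proof of (ii).} For $|\theta|\leq2$ write
\[
\pi^{j,\theta}(u):=\psi^j(u-\theta)\psi^j(u)=\gamma^j(\theta)\varphi(u)+3\eta^{j,\theta}(u),\qquad\gamma^j(\theta):=\int\pi^{j,\theta}.
\]
Then $\pi^{j,\theta}/2$ is a bump and $\eta^{j,\theta}$ is a bump of integral zero. We have $\|\eta^{j,\theta}-\eta^{j,\theta'}\|_1\leq|\theta-\theta'|$. The function $\gamma^j$ is $1$-Lipschitz on $\R$, is supported in $[-2,2]$, and has integral zero.

We use two kinds of test systems. The first are the simple systems $(\eta^{j,\theta})_j$, for $\theta$ in an $(NL)^{-1}$-net of $[-2,2]$. The second have $\alpha^i=\beta^i=\varphi$, and the $(l_i,k_i]$ are every other dyadic interval of a given length. There are fewer than $1/\eps$ systems in all, so $E_t$ and $E'_t$ are $\eps$-thin. By Proposition~\ref{prop:jn} and \eqref{eq:rm}, for all $t,c',\theta$, and $f$,
\[
\Big[\big((w_j^t[\varphi_{r_j}]^{c'})^\circ\big)_{j\geq1}\Big]\lessapprox A,\qquad\sum_{j\geq1}\big\|(w_j^t[\eta^{j,\theta}_{r_j}]^{c'})^\circ f\big\|^2\lessapprox A^2\|f\|^2.
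\]
Put $Q_j:=\chi_j(w_j^t[\varphi_{r_j}]^{c'})^\circ\chi'_jhb$ and $Q_j^\theta:=(w_j^t[\eta^{j,\theta}_{r_j}]^{c'})^\circ\chi_j'hb$. Lemma~\ref{lem:rm} gives
\begin{equation}\label{eq:Q2}
\|(Q_j(c'))_{j\geq k}\|_V^2+\sum_{j\geq k}\|Q_j^\theta(c')\|^2\lessapprox A^2\|h_kb\|^2.
\end{equation}

The kernel of $(T_j'w_j)^s[\psi_j]^c$ contains the product $\psi_j(x+y+c)\psi_j(x+y+c')$. Substituting $c'=c+r_j\theta$ we find
\begin{align*}
(T_j'w_j)^s[\psi_j]^cb&=\int_{-2}^2\Big(g_j\big(w_j^t[\pi^{j,\theta}_{r_j}]^{c'}\big)^\circ h_jb\Big)\Big|_{c'=c+r_j\theta}\dd\theta\\
&=\int_{-2}^2\gamma^j(\theta)(gQ_j)(c+r_j\theta)\dd\theta+3\int_{-2}^2(g_jQ_j^\theta)(c+r_j\theta)\dd\theta.
\end{align*}
Admissibility gives $\int_{-2}^2|g_j(c+r_j\theta)|^2\dd\theta\leq2$ for each $x$, and likewise for $h_j$. So the first line has norm $O(A)$, by the Cauchy--Schwarz inequality.

In the second line, the first integral is the convolution of $gQ_j$ with $r_j^{-1}\gamma^j(-\cdot/r_j)$. These kernels satisfy the hypothesis of Lemma~\ref{lem:lp}. The squared norm of the second integral is $\lesssim\int_{-2}^2\|Q_j^\theta(c+r_j\theta)\|^2\dd\theta$. For $c\in I$ and $j\geq k$, only $c'\in5I$ occurs. Integrating over $I$, summing over $j\geq k$, and using \eqref{eq:hb} and \eqref{eq:Q2}, we obtain the bound $\lessapprox A^2|I|$.
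\end{proof}

We can now estimate the ordered words. Given $J$ with $|J|\leq1$, define for $0\leq l\leq N$ and $m\geq0$
\begin{equation}\label{eq:words}
w_l^{(-1)}:=0,\qquad w_l^{(0)}:=J,\qquad w_l^{(m+1)}:=\sum_{l<j\leq N}T_j\big(w_j^{(m)}+T_jw_j^{(m-1)}\big).
\end{equation}
The triangle inequality only gives $|w_l^{(m)}|\leq(2N)^m$.

\begin{lemma}\label{lem:words}
For $0\leq m\leq10n$ we have $\|T_0w_0^{(m)}\|_{L^1(\T^3)}\leq2^n(2\Gamma)^m$.
\end{lemma}
\begin{proof}
We run the recursion \eqref{eq:words} with modified operators and call the result $\tilde w_l^{(m)}$. The constant sequence $\tilde w_l^{(0)}=J$ is $A_0$-regular with $A_0:=3\cdot2^{n/2}$, by Schur's test. Put $A_m:=(2\Gamma)^mA_0$.

Suppose that $\tilde w^{(i)}$ is $A_i$-regular for $i\leq m$. Take the modification $T'_j$ that Lemma~\ref{lem:step}(ii) provides for $\tilde w^{(m-1)}$. Then $\tilde w_j^{(m)}+T_j'\tilde w_j^{(m-1)}$ satisfies the hypothesis of Lemma~\ref{lem:step}(i) with constant $2A_m$. That part gives a further modification, and with it an $A_{m+1}$-regular sequence $\tilde w^{(m+1)}$. The lemma is applicable throughout, because all these functions are bounded by $2(2N)^{10n}\leq L$.

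Let $\|f\|_*$ be the supremum of the averages of $|f|$ over cubes in $\T^3$ of side $r_0$. If $(s,x,y)$ lies in such a cube, then $T_j$ only involves $t$ in a fixed arc of length $5r_0$. Hence $\|T_jf\|_*\leq5\|f\|_*$. For every modification,
\[
\|T_jf-T_j'f\|_*\leq10\cdot4^n\eps\|f\|_\infty.
\]
To see this for the set removed from $h$, integrate $|\psi_j|$ in $x$ and then use thinness in $s$. The set removed from $g$ is symmetric. By induction,
\[
\|w_l^{(m)}-\tilde w_l^{(m)}\|_*\leq(36N)^m\cdot10\cdot4^n\eps L\leq L^{-7}.
\]

Fix $s$. By regularity and admissibility,
\[
\Big|\iint T_0\tilde w_0^{(m)}(s,x,y)\dd x\dd y\Big|\leq A_m\int_\T\|g_0(s,t,\cdot)\|_2\|h_0(s,t,\cdot)\|_2\dd t\leq A_m.
\]
The set $\{(t,x,y):|s+t+x+y|\leq r_0\}$ is covered by $O(r_0^{-2})$ cubes of side $r_0$. So replacing $\tilde w_0^{(m)}$ by $w_0^{(m)}$ changes the integral by $O(4^nL^{-7})$. Therefore
\[
\Big|\iint T_0w_0^{(m)}(s,x,y)\dd x\dd y\Big|\leq A_m+1\leq2^n(2\Gamma)^m.
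\]
This holds for every $s$ and every $J$ with $|J|\leq1$. Multiplication by a function of $(x,y)$ commutes with all the $T_j$. Multiplying $J$ by the conjugate phase of $T_0w_0^{(m)}(s,\cdot,\cdot)$ thus moves the absolute value inside the integral. It remains to integrate in $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
\emph{Step 1. Reductions.} We may assume that $\|K\|_\infty=\|J\|_\infty=1$. Splitting the indices into residue classes modulo $2000n^2$, we may assume that $r_{j+1}\leq\eps^2r_j$.

Split the ranges of $s$ and $t$ into halves. A translation of $s$ or $t$ by $\frac12$ can be compensated by translating $x$. So we may assume that $g$ and $h$ are supported where $s\in[0,\frac12)$ and $t\in[\frac12,1)$, and that $K$ is supported where $t\in[\frac12,1)$. Replace $g_j(s,t,x)$ by $g_j(s,t,x)+\overline{g_j(t,s,x)}$, and do the same for $h_j$. This preserves admissibility and does not change $T_jK$. It makes each $T_j$ self-adjoint.

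Put $m:=10n$, $H:=2^m$, and $\rho:=1/(4\Gamma)$. Define polynomials in $\zeta$ by
\[
v_0:=K,\qquad v_j:=(1+\zeta T_j+\zeta^2T_j^2)v_{j-1}.
\]
In Steps 2 and 3 we fix $\zeta$ with $|\zeta|=\rho$. Distances are measured in the first variable, for fixed $(x,y)$, with the pseudometric $d=d_{x+y}$. The kernels of $T_l$ and $T_l^2$ are bounded by $4^n/r_l$. They are supported where $d\leq r_l$ and $d\leq2r_l$, respectively.

\emph{Step 2. An integral bound.} Let $0\leq k\leq N$ and $G\subseteq\T^3$. Suppose that, for each $1\leq l\leq k$, we have $|v_{l-1}|\leq H$ at all points within distance $3r_l$ of $G$. We claim that
\begin{equation}\label{eq:int}
\int_G|v_k|\lesssim4^n.
\end{equation}

Choose $J_0$ supported in $G$ with $|J_0|\leq1$ and $\langle v_k,J_0\rangle=\int_G|v_k|$. Define $w_l^{(i)}$ by \eqref{eq:words}, with $J_0$ and $k$ in place of $J$ and $N$. Lemma~\ref{lem:words}, with $r_l$ in the role of $r_0$, gives
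\[
\|T_lw_l^{(i)}\|_1\leq2^n(2\Gamma)^i\qquad(1\leq l\leq k,\ 0\leq i\leq m).
\]
Put $W_l:=\sum_{i=0}^m\bar\zeta^{\,i}w_l^{(i)}$. Then $W_k=J_0$, and \eqref{eq:words} together with the last estimate gives $\|W_0\|_1\lesssim4^n$. The recursion also shows that
\[
(1+\bar\zeta T_l+\bar\zeta^2T_l^2)W_l=W_{l-1}+R_l,
\]
where
\[
R_l:=\bar\zeta^{\,m+1}\big(T_lw_l^{(m)}+T_l^2w_l^{(m-1)}\big)+\bar\zeta^{\,m+2}T_l^2w_l^{(m)}.
\]
We have $\|R_l\|_1\leq3\cdot2^{n-m}$. Each word in $R_l$ contains only $T_j$ with $j\geq l$, and each of these at most twice. So $R_l$ is supported within distance $3r_l$ of $G$. By self-adjointness,
\[
\langle v_k,J_0\rangle=\langle K,W_0\rangle+\sum_{l=1}^k\langle v_{l-1},R_l\rangle.
\]
The right side is $O(4^n+NH2^{n-m})=O(4^n)$, which proves \eqref{eq:int}.

\emph{Step 3. A distributional bound.} Put
\[
P_l(s,x,y):=\frac{4^n}{r_l}\int_{d(s,t)\leq3r_l}|v_{l-1}(t,x,y)|\dd t,\qquad G_k:=\Big\{1+2\sum_{l\leq k}P_l\leq H\Big\}.
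\]
The sets $G_k$ decrease, and $G_0=\T^3$. By the kernel bounds in Step~1, for $k\geq1$ we have $|v_k|\leq H$ at all points within distance $r_k$ of $G_k$.

Fix $l$, and let $G$ be the set of points whose ball of radius $3r_l$ meets $G_{l-1}$ in positive measure. Let $2\leq i\leq l-1$. A point within $3r_i$ of $G$ is within $6r_i\leq r_{i-1}$ of $G_{i-1}$, so $|v_{i-1}|\leq H$ there. Also $|v_0|\leq1$. Thus Step~2 applies with $k=l-1$, and Fubini's theorem gives
\[
\int_{G_{l-1}}P_l\leq12\cdot4^n\int_G|v_{l-1}|\lesssim16^n.
\]
Outside $G_N$ we have $1+2\sum_l\one_{G_{l-1}}P_l>H$, as one sees from the first $k$ for which the point leaves $G_k$. By Chebyshev's inequality,
\begin{equation}\label{eq:weak}
|\{|v_N|>H\}|\leq|\T^3\setminus G_N|\lesssim2^{5n}/H=2^{-5n}.
\end{equation}

\emph{Step 4. Bernstein's inequality.} At each point of $\T^3$, the function $\zeta\mapsto\log^+(|v_N|/H)$ is subharmonic. It is at most $2N$ on the unit disc, since $|v_N|\leq3^N$ there. Let $E$ be the set of points where its mean over the circle $|\zeta|=\rho$ exceeds $1$. By \eqref{eq:weak} we have $|E|\lesssim2^{-4n}$. Outside $E$, the Poisson integral gives $|v_N|\leq e^3H$ for $|\zeta|\leq\rho/2$.

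Apply Lemma~\ref{lem:bern} to $F(\zeta):=\one_{E^c}v_N\in L^2(\T^3)$, with radius $\rho/2$ and degree $m+n$. By \eqref{eq:contr} we can take $a=\|K\|_2$. We obtain
\[
\Big\|\one_{E^c}\sum_jT_jK\Big\|_2=\|F'(0)\|\lessapprox\|K\|_2+2^{-n}.
\]
The set $E$ contributes at most $N|E|\lesssim2^{-3n}$ to the pairing with $J$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tetra}]
Substitute $x_i=-X_i$ for $i=1,2,3$ and $x_0=\tau+X_1+X_2+X_3$. The form becomes
\[
\int_{\R^4}\Psi(x_0+x_1+x_2+x_3)\prod_{i=0}^3F_i,
\]
where $F_i$ is now a function of the three variables other than $x_i$, with the same distribution as before. This expression is symmetric in the four indices. By H\"older's inequality it is at most $N\prod_i\|F_i\|_{q_i}$ for every H\"older tuple $(q_i)$, and the same holds on the torus.

Let $|F_i|\leq\one_{E_i}$, with bounded sets $E_i$. By symmetry we may assume $|E_0|\leq|E_1|\leq|E_2|\leq|E_3|=:\mu$. We first show that, for each $D\geq1$ and with a constant depending on $D$,
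\begin{equation}\label{eq:restr}
|\mathcal S_\Psi(F)|\lesssim(\log2N)^\kappa\big((|E_0||E_1|)^{1/2}+(2N)^{-D}\mu\big).
\end{equation}
Put $\lambda:=(2N)^{-4D-4}$, and take the least $n\geq10$ with $2^{-n}\leq\lambda^2$. After a dilation we have $r_1\leq10^{-2}$, $E_i\subseteq[-10^{-2},10^{-2}]^3$, and $\mu\leq\lambda$. We may then regard the form as one on $\T^4$.

Let $R:=\lfloor\lambda/\mu\rfloor$. For $k\leq R$, choose $z^k$ uniformly in $\{z\in\T^4:\sum_iz_i=0\}$ and $\sigma^k$ uniformly in $\{\sigma\in\{\pm1\}^4:\prod_i\sigma_i=1\}$, all independently. Put
\[
G_i:=\sum_{k=1}^R\sigma_i^kF_i(\cdot+z^k).
\]
Any three coordinates of $\sigma^k$ are independent, so $\E\,\mathcal S_\Psi(G)=R\,\mathcal S_\Psi(F)$.

At each point, the number $\nu_i$ of translates of $E_i$ that contain it is binomial with mean $R|E_i|\leq\lambda$. Hence $\E\nu_i^4\lesssim\lambda$ and $\E(\nu_i^4\one_{\{\nu_i\geq2\}})\lesssim\lambda^2$. Let $G_i':=G_i\one_{\{\nu_i\leq1\}}$. H\"older's inequality in $L^4$ gives
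\[
\E|\mathcal S_\Psi(G)-\mathcal S_\Psi(G')|\lesssim N\lambda^{5/4}.
\]
Since $|G_i'|\leq1$, Theorem~\ref{thm:periodic} applies with $g_j=G'_2/2$ and $h_j=G'_3/2$. It gives
\[
\E|\mathcal S_\Psi(G')|\lessapprox R(|E_0||E_1|)^{1/2}+\lambda^2.
\]
Dividing by $R\geq\lambda/(2\mu)$ proves \eqref{eq:restr}.

Now let $\theta_i\in(0,\frac12)$ with $\sum_i\theta_i=1$, and put $\theta:=\min_i\theta_i$ and $D:=1/\theta$. We have $(|E_0||E_1|)^{1/2}\leq\prod_i|E_i|^{\theta_i}$, and also
\[
\min\big((2N)^{-D}\mu,\,N|E_0|\big)\leq\mu^\theta|E_0|^{1-\theta}\leq\prod_i|E_i|^{\theta_i}.
\]
Thus \eqref{eq:restr} and the trivial bound $|\mathcal S_\Psi(F)|\leq N|E_0|$ give
\[
|\mathcal S_\Psi(F)|\lesssim(\log2N)^\kappa\prod_i|E_i|^{\theta_i}.
\]
This extends to sets of finite measure by continuity. Finally, restricted type bounds at all H\"older tuples near a tuple with positive entries imply the strong type bound at that tuple, with a comparable constant \cite[Chapter~3]{Th06}. The theorem follows.
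\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
After a dilation the $r_j$ are powers of two. For a dyadic interval $I$ of length $r_j$, let $\mathcal H_I$ be the form with kernel $\psi_j$ and with $f_0\one_I$ in place of $f_0$. Put $\mathcal H_I:=0$ for other lengths, so that $\mathcal H_{\Psi,a}=\sum_I\mathcal H_I$. Pairing the functions and using the Cauchy--Schwarz inequality, we have for every interval $I$
\begin{equation}\label{eq:single}
\frac1{|I|}\int_I\int_{|\tau|\leq|I|}\prod_{i=0}^3|f_i(x+a_i\tau)|\dd\tau\dd x\lesssim|I|\prod_{i=0}^3\langle f_i\rangle_{2,3I}.
\end{equation}

The children of a dyadic interval $I_0$ are the maximal dyadic $I\subseteq I_0$ such that $\langle f_i\rangle_{q,3I}>C\langle f_i\rangle_{q,3I_0}$ for some $i$. For large $C$, the weak type inequality for the maximal operator shows that they cover at most half of $I_0$. Let $\mathcal T$ consist of the dyadic subintervals of $I_0$ that lie in no child. We claim that
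\begin{equation}\label{eq:tree}
\Big|\sum_{I\in\mathcal T}\mathcal H_I\Big|\lesssim(\log2N)^\kappa|I_0|\prod_{i=0}^3\langle f_i\rangle_{q,3I_0}.
\end{equation}
The theorem follows by starting from the dyadic intervals of length $r_1$ and iterating over children. Indeed, the parts of the selected intervals $I_0$ outside their children are disjoint and have measure at least $|I_0|/2$, and on them $M_q(f)\geq\prod_i\langle f_i\rangle_{q,3I_0}$.

To prove \eqref{eq:tree}, assume that $I_0=[0,1)$, that the $f_i$ are supported in $3I_0$, and that $\langle f_i\rangle_{q,3I_0}=1$. Let $\lambda:=N^{2/(q-2)}$. For $I\in\mathcal T$ we have $\langle f_i\one_{\{|f_i|>\lambda\}}\rangle_{2,3I}\lesssim1/N$. By \eqref{eq:single}, removing these parts of the $f_i$ costs $O(1)$. So we may assume $|f_i|\leq\lambda$. Take the least $n\geq10$ with $2^n>N+\lambda^2$.

Let $\Omega_j$ and $\Omega_j^*$ be the unions of the intervals $I$ and $3I$, respectively, over $I\in\mathcal T$ with $|I|=r_j$. We keep only the scales $r_j\leq1$. Both sequences of sets decrease. The sum in \eqref{eq:tree} is obtained by using $f_0\one_{\Omega_j}$ and $f_1\one_{\Omega_j^*}$ at scale $r_j$. On intervals of length comparable to $r_j$, these two functions have $L^2$ averages $O(1)$.

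Introduce four variables by $\tau=\sum_kx_k$ and $x=-\sum_ka_kx_k$. Then
\[
x+a_i\tau=\sum_k(a_i-a_k)x_k
\]
does not depend on $x_i$, and it has a nonzero coefficient in each other variable. Since $a_1\neq0$, the quantities $(x,\tau,x_2,x_3)$ are coordinates on $\R^4$. Integrating over $x_2,x_3\in[0,1]$ therefore changes the form by a constant factor. On the support of the integrand, $x_0$ and $x_1$ are then bounded in terms of $a$, so we may cut them off as well.

After a fixed dilation we have a form on $\T^4$ as in Theorem~\ref{thm:periodic}, with $(s,t,x,y)=(x_2,x_3,x_1,x_0)$. The multipliers $g_j$ and $h_j$ come from $f_0\one_{\Omega_j}$ and $f_1\one_{\Omega_j^*}$. They are admissible after division by a constant. The functions $K$ and $J$ come from $f_2$ and $f_3$. They have $L^2$ norms $O(1)$ and are bounded by $\lambda$. Theorem~\ref{thm:periodic} now gives \eqref{eq:tree}.
\end{proof}

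\section{Applications}\label{sec:app}
\subsection{Truncated singular integrals}
Let $R\geq16r$, and let $\psi$ be a nonzero odd bump that is supported in $\frac12\leq|u|\leq1$ and is nonnegative for $u>0$. With $c_\psi:=\int_0^1\psi$, a change of variables gives
\begin{equation}\label{eq:kernel}
\Big|\frac{\one_{\{r<|\tau|<R\}}}{\tau}-\frac1{c_\psi}\int_r^R\psi_\lambda(\tau)\,\frac{\mathrm{d}\lambda}{\lambda}\Big|\lesssim\frac{\one_{\{|\tau|\leq r\}}}{r}+\frac{\one_{\{|\tau|\leq R\}}}{R}.
\end{equation}
The integral in $\lambda$ is a constant times an average of lacunary kernels of length at most $1+\log_2(R/r)$.

\begin{corollary}\label{cor:trunc}
Let $2<p_1,p_2,p_3<\infty$ and $1<p<2$ with $\frac1p=\sum_i\frac1{p_i}$. Then \eqref{eq:intro} holds. Moreover, with a constant independent of $a\in\R^3$,
\[
\|H_a^{r,R}(f_1,f_2,f_3)\|_{L^p(\R)}\lesssim\big(\log\log(R/r)\big)^\kappa\prod_{i=1}^3\|f_i\|_{L^{p_i}(\R)}.
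\]
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{thm:tetra}, duality, and \eqref{eq:kernel}. The right side of \eqref{eq:kernel} is handled by H\"older's inequality.

For the second claim we may assume $a\neq0$. Apply \eqref{eq:intro} to $F_i(X):=f_i(a\cdot X)\one_{\{|X^\perp|\leq\varrho+R\}}$, where $X^\perp$ is the component of $X$ orthogonal to $a$. Where $|X^\perp|\leq\varrho$ we have $S^{r,R}(F_1,F_2,F_3)(X)=H_a^{r,R}(f_1,f_2,f_3)(a\cdot X)$. Divide by $(\pi\varrho^2/|a|)^{1/p}$ and let $\varrho\to\infty$.
\end{proof}

The scales in Theorem~\ref{thm:tetra} need not be consecutive. This gives an estimate without truncation.

\begin{corollary}
Let $p_0,\ldots,p_3$ be as in Theorem~\ref{thm:tetra} and let $\psi$ be a bump of integral zero. For every $\sigma>1$, with a constant that also depends on $\sigma$,
\[
\Big(\sum_{k\in\Z}|\mathcal S_{\psi_{2^k}}(F)|^\sigma\Big)^{1/\sigma}\lesssim\prod_{i=0}^3\|F_i\|_{L^{p_i}}.
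\]
\end{corollary}
\begin{proof}
Normalize the $F_i$. Apply Theorem~\ref{thm:tetra} to any $N$ scales, with signs adapted to the real parts and then to the imaginary parts. The moduli of any $N$ terms then sum to $O((\log2N)^\kappa)$. So the $N$-th largest term is $O((\log2N)^\kappa/N)$.
\end{proof}

\subsection{Weighted and vector-valued estimates}
Let $2<q<4$, and let $q<p_1,p_2,p_3\leq\infty$ be such that $\frac1p:=\sum_i\frac1{p_i}>\frac1{q'}$. For weights $\omega_1,\omega_2,\omega_3$ with product $\omega$, put
\[
[\vec\omega]:=\sup_I\ \langle\omega\rangle_{\frac{1}{\frac1p-\frac1{q'}},I}\prod_{i=1}^3\langle\omega_i^{-1}\rangle_{\frac1{\frac1q-\frac1{p_i}},I}.
\]
This is the characteristic of the class $A_{\vec p,((q,q,q),q')}$ of \cite[Definition~2.1]{Ni19}.

We use the following result from \cite[Corollaries~4.2 and~4.6]{Ni19}, where Lemmas~2.5 and~2.9 of that paper pass from $M_q$ to sparse forms. Suppose that a trilinear operator $T$ satisfies $|\langle T(f_1,f_2,f_3),f_0\rangle|\leq\|M_q(f)\|_1$ for all bounded compactly supported $f_i$. Then it extends to an operator with
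\begin{equation}\label{eq:weighted}
\|T(f_1,f_2,f_3)\,\omega\|_{L^p}\lesssim[\vec\omega]^{\max\left(\frac{\frac1q}{\frac1q-\frac1{p_1}},\,\frac{\frac1q}{\frac1q-\frac1{p_2}},\,\frac{\frac1q}{\frac1q-\frac1{p_3}},\,\frac{\frac1q}{\frac1p-\frac1{q'}}\right)}\prod_{i=1}^3\|f_i\omega_i\|_{L^{p_i}}.
\end{equation}
Moreover, let $(u_1,u_2,u_3,u)$ satisfy the same conditions as $(p_1,p_2,p_3,p)$. Then the componentwise extension of $T$ satisfies \eqref{eq:weighted} with the norms $L^{p_i}(\ell^{u_i})$ and $L^p(\ell^u)$, and with some power of $[\vec\omega]$.

\begin{corollary}
Let $a_1,a_2,a_3\in\R$ be distinct and nonzero, and let $R\geq16r$. Then
\[
T:=\big(\log\log(R/r)\big)^{-\kappa}H_a^{r,R}
\]
satisfies \eqref{eq:weighted} and its vector-valued version, uniformly in $r$ and $R$. In particular, $H_a^{r,R}$ maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ to $L^p$ with norm $O((\log\log(R/r))^\kappa)$ for all $2<p_i\leq\infty$ with $\frac23<p<2$.
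\end{corollary}
\begin{proof}
Rescaling $\tau$ leaves $R/r$ unchanged, so we may assume $|a_i|\leq1$. By Theorem~\ref{thm:sparse} and \eqref{eq:kernel}, a constant multiple of $T$ satisfies the hypothesis of the quoted result. Here the two terms on the right of \eqref{eq:kernel} are estimated by summing \eqref{eq:single} over a partition of $\R$ into intervals of length $r$ or $R$. For the last statement, take all weights equal to $1$ and $q$ close to $2$.
\end{proof}

\begin{thebibliography}{NPTV02}
\bibitem[CDO18]{CDO18} A.~Culiuc, F.~Di Plinio, and Y.~Ou. Domination of multilinear singular integrals by positive sparse forms. \emph{J. Lond. Math. Soc.} 98, 2018.
\bibitem[DKT19]{DKT19} P.~Durcik, V.~Kova\v{c}, and C.~Thiele. Power-type cancellation for the simplex Hilbert transform. \emph{J. Anal. Math.} 139, 2019.
\bibitem[GK70]{GK70} I.~C.~Gohberg and M.~G.~Krein. \emph{Theory and applications of Volterra operators in Hilbert space}. Amer. Math. Soc., 1970.
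\bibitem[Hu26]{Hu26} B.~Hu. Sparse domination and an extended $L^p$ range for the trilinear Hilbert transform. arXiv:2610.39096, 2026.
\bibitem[KTZ15]{KTZ15} V.~Kova\v{c}, C.~Thiele, and P.~Zorin-Kranich. Dyadic triangular Hilbert transform of two general functions and one not too general function. \emph{Forum Math. Sigma} 3, 2015.
\bibitem[LT99]{LT99} M.~Lacey and C.~Thiele. On Calder\'on's conjecture. \emph{Ann. of Math.} 149, 1999.
\bibitem[LMO20]{LMO20} K.~Li, J.~M.~Martell, and S.~Ombrosi. Extrapolation for multilinear Muckenhoupt classes and applications. \emph{Adv. Math.} 373, 2020.
\bibitem[NPTV02]{NPTV02} F.~Nazarov, G.~Pisier, S.~Treil, and A.~Volberg. Sharp estimates in vector Carleson imbedding theorem and for vector paraproducts. \emph{J. Reine Angew. Math.} 542, 2002.
\bibitem[Ni19]{Ni19} Z.~Nieraeth. Quantitative estimates and extrapolation for multilinear weight classes. \emph{Math. Ann.} 375, 2019.
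\bibitem[OA26a]{OA26a} OpenAI. The maximal triangular Hilbert transform at the symmetric point. Preprint, github.com/openai/math, 2026.
\bibitem[OA26b]{OA26b} OpenAI. An $L^3$ bound for the trilinear Hilbert transform. Preprint, github.com/openai/math, 2026.
\bibitem[St61]{St61} E.~M.~Stein. On limits of sequences of operators. \emph{Ann. of Math.} 74, 1961.
\bibitem[SBT17]{SBT17} D.~Sutter, M.~Berta, and M.~Tomamichel. Multivariate trace inequalities. \emph{Comm. Math. Phys.} 352, 2017.
\bibitem[Ta16]{Ta16} T.~Tao. Cancellation for the multilinear Hilbert transform. \emph{Collect. Math.} 67, 2016.
\bibitem[Th06]{Th06} C.~Thiele. \emph{Wave packet analysis}. CBMS Regional Conference Series in Mathematics 105, Amer. Math. Soc., 2006.
\bibitem[Yo36]{Yo36} L.~C.~Young. An inequality of the H\"older type, connected with Stieltjes integration. \emph{Acta Math.} 67, 1936.
\bibitem[ZK17]{ZK17} P.~Zorin-Kranich. Cancellation for the simplex Hilbert transform. \emph{Math. Res. Lett.} 24, 2017.
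\end{thebibliography}

\end{document}
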